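\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\Rr}{\mathscr{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\II}{\mathfrak{I}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\AD}{AD}
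\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ft}{Ft}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Symm}{Symm}

\swapnumbers
\theoremstyle{definition}
\newtheorem{defi}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}
\numberwithin{equation}{section}

\title[Aubert--Zelevinsky duality as a Fourier transform]{Aubert--Zelevinsky duality as a Fourier transform, and an algorithm for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a non-Archimedean local field of characteristic $0$. Lanard and M\'inguez found an algorithm for the Aubert--Zelevinsky dual of an irreducible representation of the split groups $\SO_{2n+1}(F)$ and $\Sp_{2n}(F)$. We prove that their algorithm computes the Fourier transform of simple perverse sheaves on Vogan varieties, twisted by an explicit sign character. We also prove that it computes the dual for all unitary and odd special orthogonal groups, and for quasi-split even orthogonal groups. For an arbitrary connected reductive group, in any characteristic, we show that the duality is the same Fourier transform, provided that the local Langlands correspondence is compatible with parabolic induction and satisfies the Kazhdan--Lusztig hypothesis. In both settings it follows that the duality permutes ABV-packets.
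\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $F$ be a non-Archimedean local field. Generalizing a construction of Zelevinsky \cite{Z}, Aubert \cite{Au} defined an involution $\pi\mapsto\widehat\pi$ on the irreducible smooth representations of any connected reductive group over $F$. For $\GL_n(F)$, its effect on Langlands parameters is understood both combinatorially and geometrically. M{\oe}glin and Waldspurger \cite{MW} computed it by a recursion on multisegments, and identified it with a duality between orbits of quiver representations. Evens and Mirkovi\'c \cite{EM} then related the involution, on Iwahori-spherical representations, to the Fourier transform of perverse sheaves.

\subsection{}
Suppose that $F$ has characteristic $0$ and that $G$ is the split group $\SO_{2n+1}(F)$ or $\Sp_{2n}(F)$. The irreducible representations $\pi(y)$ of $G$ are labelled by Langlands data $y$, which can be written as symmetric multisegments with signs. Building on \cite{AM}, Lanard and M\'inguez \cite{LM} defined a recursion $\AD$ on these data and proved that $\widehat{\pi(y)}=\pi(\AD(y))$. Bonnel \cite{Bo} has since given a second algorithm for the same groups. Three problems are left open in \cite{LM}: the other classical groups, fields of positive characteristic, and the geometric meaning of $\AD$.

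\subsection{}
The last problem is part of a general expectation. Following Vogan \cite{Vo}, an enhanced $L$-parameter $y$ defines a simple equivariant perverse sheaf $\PP(y)$ on a vector space, and the duality should correspond to the Fourier transform \cite[\S10.3.4]{CFMMX}. The strongest result that we know is due to Antor and Okada \cite{AO}. Using graded Hecke algebras, they prove such a formula for the unipotent representations of the inner forms of adjoint unramified groups. For classical groups, Hazeltine and Lo \cite{HL} interpret the bad parity part of $\AD$ as the Pyasetskii involution on orbits. Lo and Ray \cite{LR} show, as a step towards the general case, that parabolic induction is adjoint to a pullback of sheaves. The expected consequence for ABV-packets is stated as a conjecture in \cite[Conjecture 13.1]{CHL}.

\subsection{}
We prove two theorems. Write $y\mapsto\FF(y)$ for the permutation of the sheaves $\PP(y)$ given by the Fourier transform followed by the twist by $\det(\Ad\,|\Lie H)$, where $H$ is the centralizer of the infinitesimal parameter. The precise definition and statements are in Section \ref{sec:def}.

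\begin{thmA}
Let $F$ have characteristic $0$. Let $G$ be a symplectic, odd special orthogonal or unitary group, quasi-split or not, or a quasi-split even orthogonal group. For every irreducible representation $\pi(y)$ of $G$, labelled by the endoscopic classification,
\[
\widehat{\pi(y)}=\pi(\FF(y))=\pi(\AD(y)).
\]
\end{thmA}

\begin{thmB}
Let $F$ have any characteristic, and let $G$ be a pure inner form of a quasi-split connected reductive group. Suppose that the local Langlands correspondence for this family of forms and for their Levi subgroups is compatible with parabolic induction and satisfies the Kazhdan--Lusztig hypothesis. Then $\widehat{\pi(y)}=\pi(\FF(y))$ for every $y$.
\end{thmB}

Theorem A does not use the Kazhdan--Lusztig hypothesis. Its geometric part is new even for the groups of \cite{LM}.

\subsection{}
Both proofs compare two operators on the Grothendieck group: Aubert's operator $D$, and the transpose $\Phi$ of the Fourier transform. There are three main points.
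\begin{itemize}
\item The operator $\Phi$ is given by an Euler characteristic integral over a half-space. From this we see that, like $D$, it commutes with induction and acts by a fixed sign modulo induced representations.
\item It follows by induction that $D\Phi$ is unipotent. Under the Kazhdan--Lusztig hypothesis $D\Phi$ is also a signed permutation, so it is the identity. This proves Theorem B.
\item For classical groups we prove $D=\Phi$ by computing Jacquet modules. A triangularity argument then recovers the permutation of the irreducible representations from the matrix of $D$ on standard modules. Since $\FF$ depends only on the combinatorics of $y$, the theorem of \cite{LM} gives $\FF=\AD$.
\end{itemize}

\subsection{}
Here is an example showing the role of the twist. Let $G$ be the split group $\OO_4(F)$, and let $y$ be $[-1,1]+[0,0]$ on the line of the trivial character, with both signs $+$. Then $H=\OO_2\times\GL_1$ acts on $\C^2$, and $\PP(y)$ is the constant sheaf. Its Fourier transform is supported at the origin, and the twisting character is the determinant of $\OO_2$. Hence $\FF(y)$ is $[-1,-1]+[1,1]+2[0,0]$ with sign $-$. The algorithm $\AD$ gives the same answer.

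\subsection{}
In the setting of either theorem, we deduce that the duality permutes ABV-packets and their distributions according to the Pyasetskii involution (Corollary \ref{cor:ABV}). This is \cite[Conjecture 13.1]{CHL}, the hypothesis under which \cite[Theorem 1.4]{CHL} obtains the equality of Arthur packets and ABV-packets together with their atomic stability. We also carry Theorem A over to split $\SO_{2n+1}$ and $\Sp_{2n}$ in positive characteristic, with Langlands data defined through close local fields (Corollary \ref{cor:charp}).

\subsection{}
Some limitations remain. We do not know how to remove the Kazhdan--Lusztig hypothesis from Theorem B. For non-quasi-split even orthogonal groups, Theorem A holds up to a twist by the determinant, and holds exactly if one grants the twisted endoscopic character identities (Remark \ref{rem:O}). Quaternionic and metaplectic groups are not treated. Like \cite{LM}, we take the endoscopic classification as given; see \cite[\S0.4]{AGIKMS} for what it depends on. Finally, the main theorem of \cite{LM} is used, and not reproved, in the equality $\FF=\AD$.

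\subsection{}
Sections \ref{sec:prelim} and \ref{sec:classical} collect the results that we quote. Section \ref{sec:def} defines $\FF$ and states the main theorems, and Section \ref{sec:prop} establishes its basic properties. Theorem B is proved in Section \ref{sec:proofred}. Section \ref{sec:der} studies derivatives, and Section \ref{sec:proofcl} proves Theorem A. Section \ref{sec:cons} contains the two corollaries.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Aubert--Zelevinsky involution}\label{sub:Aubert}
For a reductive group $G$ over $F$, let $\Rr(G)$ be the complexified Grothendieck group of its smooth representations of finite length. Induction and Jacquet functors are normalized. If $G$ is connected, set
\[
D=\sum_{P=MU}(-1)^{\dim A_M}\Ind_P^G\circ\Jac_P^G,
\]
where $P$ runs over the standard parabolic subgroups and $A_M$ is the split center of $M$. By \cite{Au}, $D$ is an involution, it commutes with parabolic induction, and $D\pi=\pm\widehat\pi$ with $\widehat\pi$ irreducible whenever $\pi$ is irreducible.

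\subsection{Euler integrals and the Fourier transform}\label{sub:Euler}
We write $\int_Yt$ for the integral of a semialgebraically constructible function $t$, possibly vector valued, against the compactly supported Euler characteristic. We use the following standard facts.
\begin{enumerate}
\item[(E1)] Fubini's theorem holds. A complex affine space has Euler characteristic $1$, and a closed real half-space in it has Euler characteristic $0$.
\item[(E2)] If a compact torus $T$ acts on $Y$ and preserves $t$, then $\int_Yt=\int_{Y^T}t$.
\item[(E3)] If $s$ is an automorphism of finite order of $Y$ and of a constructible complex $\mathcal F$, then $\tr(s,R\Gamma_c(Y,\mathcal F))=\int_{n\in Y^s}\tr(s,\mathcal F_n)$.
\end{enumerate}
Superscripts denote fixed points, and traces on complexes are alternating sums.

Let $X$ be a complex vector space and $\mathcal F$ a $\C^\times$-equivariant, or just monodromic, constructible complex on $X$. Its Fourier--Sato transform is a complex on $X^*$ with stalks
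\[
(\Ft\mathcal F)_\xi=R\Gamma_c(\{n\in X:\re\pair{n,\xi}\le0\},\mathcal F).
\]
The functor $\Ft[\dim X]$ is an equivalence. It preserves perversity and characteristic cycles, commutes with external products, and its square is the pullback by $-1$ (see \cite{Br} and \cite[\S\S3.7, 10.3]{KS}). It respects equivariance under linear group actions. For a $\C^\times$-invariant constructible function $t$ on $X$, we set likewise $\Ft t(\xi)=\int_{\re\pair{n,\xi}\le0}t(n)$. Then $\Ft\Ft t=t$ and $\Ft(t\boxtimes t')=\Ft t\boxtimes\Ft t'$.

\subsection{Graded Lie algebras}\label{sub:graded}
Let $J$ be a complex reductive group, possibly disconnected. Let $x\in\fj=\Lie J$ be hyperbolic, that is, semisimple with real eigenvalues in every algebraic representation. Let $\fj_a$ be the $a$-eigenspace of $\operatorname{ad}x$, and put
\[
H=Z_J(x),\qquad \fh=\fj_0,\qquad X=\fj_1,\qquad X^*=\fj_{-1}.
\]
A nondegenerate invariant form on $\fj$ puts $X$ and $X^*$ in duality. The subgroup $\exp(\C x)\subset H$ acts on $X$ by homotheties, so equivariant complexes are monodromic.

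We recall some standard facts (see \cite{Lu}). The group $H$ has finitely many orbits in $X$. Each $e\in X$ belongs to a \emph{graded triple}, that is, an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\fh$ and $f\in X^*$. This triple is unique up to $Z_H(e)$. Its centralizer in $H$ is a maximal reductive subgroup of both $Z_H(e)$ and $Z_H(f)$.

Let $\YY(J,x)$ be the set of $H$-classes of pairs $y=(e,\tau)$, where $\tau$ is an irreducible representation of $A_e=\pi_0(Z_H(e))$. Write $C(y)$ for the orbit of $e$, $d(y)$ for its dimension, and $\PP(y)$ for the corresponding simple perverse sheaf. Let $\KK(J,x)$ be the space of complex linear forms on the Grothendieck group of $H$-equivariant constructible complexes on $X$. It has two bases. The first is
\[
S(e,\tau):\mathcal F\mapsto\sum_i(-1)^i[\mathcal H^i_e\mathcal F:\tau].
\]
The second is the basis $B(y)$ dual to the classes $(-1)^{d(y)}\PP(y)$. The support condition on $\PP(y)$ gives
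\begin{equation}\label{eq:triB}
B(y)\in S(y)+\sum_{y'}\Z\,S(y'),\qquad C(y)\subset\overline{C(y')}\setminus C(y').
\end{equation}
As in \cite{ABV}, it is convenient to use traces. For $s\in Z_H(e)$ of finite order, put
\[
\delta_{e,s}=\sum_\tau\tr\tau(s)\,S(e,\tau):\mathcal F\mapsto\tr(s,\mathcal F_e).
\]
These forms span $\KK(J,x)$. Since $J^s$ is reductive, we can always choose a graded triple through $e$ that is fixed by $s$.

\subsection{Vogan varieties}\label{sub:Vogan}
Let $G$ be connected and quasi-split, with dual group $G^\vee$. An infinitesimal parameter $\lambda:W_F\to{}^LG$ can be written $\lambda(w)=\lambda_b(w)|w|^x$, with $\lambda_b$ bounded and $x$ hyperbolic and fixed by $\lambda_b$. Take $J=Z_{G^\vee}(\lambda_b)$. Then $H$ is the centralizer of $\lambda$, $X$ is the Vogan variety of $\lambda$, and $\YY_\lambda=\YY(J,x)$ is the set of enhanced $L$-parameters with infinitesimal parameter $\lambda$ \cite{Vo,CFMMX}. We write $\KK_\lambda=\KK(J,x)$.

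\section{Representation theory of classical groups}\label{sec:classical}

\subsection{}\label{sub:Tadic}
Let $E$ be $F$, or a quadratic extension of $F$ in the unitary case. We fix a Witt tower of groups $\Sp(W)$, $\SO(W)$ with $\dim W$ odd, $\OO(W)$ with $\dim W$ even, or $\UU(W)$. Let $\Rr$ be the direct sum of their Grothendieck groups, graded by $\dim W$.

The letter $\rho$ denotes a supercuspidal representation of some $\GL_d(E)$, and $\rho^\vee$ is its contragredient, conjugated in the unitary case. For a segment $\Delta=[a,b]_\rho=\{\rho|\cdot|^a,\dots,\rho|\cdot|^b\}$ we put
\[
\Delta^-=[a,b-1]_\rho,\qquad{}^-\Delta=[a+1,b]_\rho,\qquad\Delta^\vee=[-b,-a]_{\rho^\vee}.
\]
If $\rho$ is unitary, the center of $\Delta$ is $c(\Delta)=(a+b)/2$. We identify $\Delta$ with the essentially square-integrable representation that it defines. Then $\Rr^{\GL}=\bigoplus_d\Rr(\GL_d(E))$ is the polynomial ring on the segments, and Jacquet functors make it a Hopf algebra \cite{Z}. Let $\II$ be its augmentation ideal.

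Induction $\rtimes$ makes $\Rr$ an $\Rr^{\GL}$-module, on which $u$ and $u^\vee$ act in the same way. Jacquet functors make it a comodule, $\mu^*(v)=\sum v_{(1)}\otimes v_{(2)}\in\Rr^{\GL}\otimes\Rr$. Tadi\'c's formula (\cite{Ta}, \cite[\S\S1, 15]{MT}) reads
\begin{equation}\label{eq:Tadic}
\mu^*(u\rtimes v)=\sum u_{(1)}u_{(3)}^\vee v_{(1)}\otimes(u_{(2)}\rtimes v_{(2)}).
\end{equation}
Let $\Jac_\rho v$ be the coefficient of $\rho$ in $\mu^*(v)$. Let $\ell_\rho$ and $r_\rho$ be the analogous left and right derivatives on $\Rr^{\GL}$. These are derivations. We have $\ell_\rho\Delta=\Delta^-$ if $\Delta$ ends with $\rho$, and $r_\rho\Delta={}^-\Delta$ if $\Delta$ begins with $\rho$; their other values on segments are zero. By \eqref{eq:Tadic},
\begin{equation}\label{eq:Leib}
\Jac_\rho(u\rtimes v)=(\ell_\rho u+r_{\rho^\vee}u)\rtimes v+u\rtimes\Jac_\rho v.
\end{equation}

Let $D$ be the sum of the operators $(-1)^r\Ind\circ\Jac$ over the stabilizers of the standard isotropic flags, where $r\ge0$ is the length of the flag. By the usual formula for the antipode $\mathsf A$ of $\Rr^{\GL}$,
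\begin{equation}\label{eq:Dclass}
Dv=\sum\mathsf A(v_{(1)})\rtimes v_{(2)}.
\end{equation}
For the connected groups this is the operator of \ref{sub:Aubert}. For $\OO(W)$ it is again an involution taking an irreducible $\pi$ to $\pm\widehat\pi$ with $\widehat\pi$ irreducible; see \cite{Ja}, \cite[Appendix B]{AGIKMS} and \cite{CK}. Formula \eqref{eq:Dclass} fixes our normalization of $\widehat\pi$ in that case.

\subsection{Langlands data}
The $L$-parameters of the tower are (conjugate) self-dual representations of $W_E\times\mathrm{SL}_2(\C)$ of a fixed sign $\kappa$ \cite[\S8]{GGP}. A centered segment $[-a,a]_\rho$, with $\rho$ unitary, is \emph{good} if $\rho\boxtimes S_{2a+1}$ is self-dual of sign $\kappa$. It is \emph{bad} if this representation is self-dual of sign $-\kappa$.

Let $\Symm$ be the set of multisegments $\m=\m^\vee$ in which bad segments have even multiplicity. Call $\fa\in\Symm$ \emph{discrete} if it is a sum of distinct good segments. Every $\m\in\Symm$ has the form $\n+\n^\vee+\fa$ with $\fa$ discrete. Let $\Symm^\varepsilon$ be the set of pairs $(\m,\varepsilon)$, where $\varepsilon$ assigns a sign to each distinct good segment of $\m$. For $\m'\le\m$, let $\varepsilon(\m')$ be the product of the signs of the good segments of $\m'$, with multiplicity.

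The Langlands data of the tower form the subset $\YY\subset\Symm^\varepsilon$ defined by the conditions in the table and by $\varepsilon(\m)=\zeta$. Here $\zeta=\pm1$ is the normalized Hasse invariant of the tower, equal to $1$ for $\Sp$.
\begin{center}
\begin{tabular}{c|cccc}
&$\Sp_{2n}$&$\SO_{2n+1}$&$\OO_{2n}$&$\UU_n$\\ \hline
$\kappa$&$+$&$-$&$+$&$(-1)^{n-1}$\\
$\deg\m$&$2n+1$&$2n$&$2n$&$n$\\
$\det\m$&$1$&$1$&$\operatorname{disc}W$&no condition
\end{tabular}
\end{center}

We use three properties of the endoscopic classification. The first two are as follows.
\begin{enumerate}
\item[(C1)] The irreducible tempered representations of the tower are parametrized by the $y\in\YY$ whose segments are all centered.
\end{enumerate}
For general $y=(\m,\varepsilon)$, induce the product of the segments of negative center together with the tempered representation given by the centered ones. This gives the standard module $S(y)$, with Langlands subrepresentation $\pi(y)$.
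\begin{enumerate}
\item[(C2)] For every segment $\Delta$, we have $\Delta\rtimes S(\m,\varepsilon)=\sum_{\varepsilon'}S(\m+\Delta+\Delta^\vee,\varepsilon')$, where $\varepsilon'$ runs over the extensions of $\varepsilon$.
\end{enumerate}
Put $\|y\|^2=\sum_{\Delta\in\m}\deg(\Delta)c(\Delta)^2$. The Langlands classification (\cite[XI.2.13]{BW}, and \cite{BJ} for $\OO(W)$) says that the $\pi(y)$ are exactly the irreducible representations, and that
\begin{equation}\label{eq:tripi}
\pi(y)\in S(y)+\sum_{\|y'\|<\|y\|}\Z\,S(y').
\end{equation}

\subsection{Endoscopic characters}\label{sub:endo}
Let $\MM$ be the vector space with basis $[\m]$, $\m\in\Symm$. It is an $\Rr^{\GL}$-module through $\Delta\cdot[\m]=[\m+\Delta+\Delta^\vee]$. When $\m'+\m''$ satisfies the conditions of the table, put
\[
\Theta([\m'],[\m''])=\sum_{\varepsilon(\m'+\m'')=\zeta}\varepsilon(\m'')\,S(\m'+\m'',\varepsilon),
\]
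and extend bilinearly. These elements span $\Rr$. Property (C2) gives
\begin{equation}\label{eq:bal}
u\rtimes\Theta(v',v'')=\Theta(u\cdot v',v'')=\Theta(v',u\cdot v'')\qquad(u\in\Rr^{\GL}).
\end{equation}
Let $\fa$ be discrete. If it contains a segment $\Delta$ of length at least $2$ ending with $\rho$, put $\partial_\rho[\fa]=[\fa-\Delta+{}^-\Delta^-]$. Otherwise put $\partial_\rho[\fa]=0$. The third property is:
\begin{enumerate}
\item[(C3)] For $\fa,\fb$ discrete, $\Jac_\rho\Theta([\fa],[\fb])=\Theta(\partial_\rho[\fa],[\fb])+\Theta([\fa],\partial_\rho[\fb])$.
\end{enumerate}

These properties are known for the groups of Theorem A. For (C1), (C2) and the endoscopic character identities, see \cite{Ar,Mok,AGIKMS} in the quasi-split case and \cite{KMSW,MR,Is} otherwise. The identities say that $\Theta([\fa],[\fb])$ is the transfer of the product of the stable characters attached to $\fa$ and $\fb$, up to a Kottwitz sign which is constant along the tower. Jacquet functors commute with transfer (\cite{Hi}, \cite[\S6, Appendix C]{Xu}), and $\Jac_\rho$ takes the stable character of $\fa$ to that of $\partial_\rho[\fa]$ (\cite[\S7]{Xu}). This is (C3). See also \cite[Appendix C]{AGIKMS} for all quasi-split classical groups, and \cite[\S3.4]{MR} for their inner forms.

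\subsection{The Vogan varieties of a classical group}\label{sub:model}
Let $\lambda$ be the support of some $\m\in\Symm$, counted with multiplicity. Take a space $V=\bigoplus_\rho V_\rho$, where $\dim V_\rho$ is the multiplicity of $\rho$ in $\lambda$, with a nondegenerate form pairing $V_\rho$ and $V_{\rho^\vee}$. For $\rho$ unitary, the form is alternating on $\bigoplus_aV_{\rho|\cdot|^a}$ if $\rho$ is self-dual of sign $-\kappa$. It is symmetric on the rest of $V$. Let $J$ be the group of isometries preserving each $\bigoplus_aV_{\rho|\cdot|^a}$, and let $x$ act by $a$ on $V_{\rho|\cdot|^a}$. We use the trace form on $\fj$.

Then $H$ is the group of graded isometries, and $X$ is the space of skew-adjoint maps $e$ with $eV_\rho\subset V_{\rho|\cdot|}$. This is the Vogan variety of $\lambda$. For $\Sp_{2n}$, we have enlarged the centralizer by the central factor $\{\pm1\}$, which is harmless.

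The graded Jordan strings of an element $n$ of $X$ or $X^*$ form a multisegment, whose class in $\MM$ we denote by $[n]$. In a graded triple, $[e]=[f]$. This classifies the orbits by the $\m\in\Symm$ of support $\lambda$. The centralizer of a triple is a product of classical groups indexed by the segments, and it has an orthogonal factor exactly for each good segment \cite[\S\S4, 8]{GGP}. Thus $\Symm^\varepsilon=\bigsqcup_\lambda\YY_\lambda$, and the element $-1\in H$ acts on $\PP(\m,\varepsilon)$ by $\varepsilon(\m)$.

We identify the standard module $S(y)$ with the linear form $S(y)$, so that $\Rr$ becomes a direct summand of $\bigoplus_\lambda\KK_\lambda$. Suppose that $(V,e)$ is the orthogonal sum of pieces of types $\m'$ and $\m''$, and that $s$ acts on them by $1$ and $-1$. Then
\begin{equation}\label{eq:Thetadelta}
\Theta([\m'],[\m''])=\tfrac12(\delta_{e,s}+\zeta\,\delta_{e,-s}).
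\end{equation}

\subsection{The Lanard--M\'inguez algorithm}\label{sub:LM}
An element of $\Symm^\varepsilon$ is the sum of its parts supported on the sets $\Z_\rho\cup\Z_{\rho^\vee}$, where $\Z_\rho=\{\rho|\cdot|^k:k\in\Z\}$. We call these sets lines. They are of five types. If $\Z_\rho\ne\Z_{\rho^\vee}$, the line is ugly. Otherwise its centered segments are all good or all bad, and its exponents are all integers or all half-odd integers.

In \cite[\S5]{LM}, a map $\AD$ is defined by a recursion $\AD(y)=y_1+\AD(y^\#)$, in which $y_1$ is formed from the ends of a chain of segments of $y$. We need only that $\AD$ acts line by line, by a rule which depends only on the type of the line. It is therefore defined on $\Symm^\varepsilon$ for every tower.

\begin{thm}[{\cite[Theorem 5.4.1]{LM}}]\label{thm:LM}
For the split groups $\SO_{2n+1}$ and $\Sp_{2n}$ in characteristic $0$, we have $\widehat{\pi(y)}=\pi(\AD(y))$ for all $y\in\YY$.
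\end{thm}

\section{Definition of the Fourier transform}\label{sec:def}

Let $(J,x)$ be as in \ref{sub:graded}.

\subsection{From $X^*$ to $X$}
Following \cite{AO}, we return from $X^*$ to $X$ by a complex conjugation. Choose a maximal compact subgroup $K\subset J$ with $ix\in\Lie K$, and let $\sigma$ be the antiholomorphic involution fixing $K$. Then $\sigma x=-x$. Hence $\theta=-\sigma$ is an antilinear isomorphism $X\to X^*$, equivariant with respect to $\sigma:H\to H$.

\begin{lem}\label{lem:theta}
Let $(e,h,f)$ be a graded triple fixed by $s\in H$. Then $\theta(e)$ is conjugate to $f$, and $\tr(s,(\theta^*\mathcal G)_e)=\tr(s,\mathcal G_f)$ for every equivariant complex $\mathcal G$ on $X^*$.
\end{lem}

\begin{proof}
The element $\nu=x-h/2$ is hyperbolic, and it is centralized by the triple and by $Z_H(e,h,f)$. Let $K_0$ be a maximal compact subgroup of $Z_H(e,h,f)$. It contains $\exp(i\R\nu)$ and commutes with the image of $\mathrm{SU}(2)$ given by the triple. So $K_0$ and this image lie in a maximal compact subgroup $K'$ of $J$, and $ix\in\Lie K'$.

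Write $K'=gKg^{-1}$ with $g=\exp p$ and $p\in i\Lie K$. The involutions attached to $K$ and $K'$ differ by $\Ad(g^2)$, and both send $x$ to $-x$. Thus $g^2$ fixes $x$. As $p$ is hyperbolic, $[p,x]=0$ and $g\in H$. After conjugating by $g^{-1}$ we may assume that $K'=K$. Then $\theta(e)=f$, and the formula holds for $s\in K_0$. Both sides depend only on the component of $s$ in $Z_H(e,h,f)$, and $K_0$ meets every component.
\end{proof}

\subsection{The permutation $\FF$}
Let $\omega(g)=\det(\Ad g\,|\,\fh)$. This is a character of $H/H^\circ$ with values in $\{\pm1\}$. In the situation of \ref{sub:model}, it is the product of the characters $\det^{\dim V_\rho-1}$ of the orthogonal factors $\OO(V_\rho)$ of $H$.

\begin{defi}
For an equivariant complex $\mathcal F$ on $X$, put
\[
\FF(\mathcal F)=\omega\otimes\theta^*\Ft(\mathcal F)[\dim X].
\]
This functor permutes the simple perverse sheaves, and we write $\FF(\PP(y))=\PP(\FF(y))$. Let $\Phi$ be the operator on $\KK(J,x)$ which is transpose to $(-1)^{\dim H+\dim X}\FF$.
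\end{defi}

By Lemma \ref{lem:theta}, the permutation does not depend on $K$. It does not depend on the invariant form either, since rescaling the form on the simple factors of $\fj$ changes the pairing of $X$ and $X^*$ by a central element of $H$. By definition,
\begin{equation}\label{eq:PhiB}
\Phi B(\FF(y))=\epsilon(y)B(y),\qquad\epsilon(y)=(-1)^{\dim H+\dim X+d(y)+d(\FF(y))}.
\end{equation}

\subsection{Main Theorems}
The following theorem contains Theorem A.

\begin{thm}\label{thm:classical}
We have $\FF=\AD$ on $\Symm^\varepsilon$. For every tower of classical groups satisfying \textup{(C1)--(C3)} and every $y\in\YY$,
\[
D\pi(y)=\epsilon(y)\,\pi(\FF(y))=\epsilon(y)\,\pi(\AD(y)).
\]
\end{thm}

Now let $G$ be connected and quasi-split. For each standard Levi subgroup $M$, including $G$, suppose that we are given a bijection $y\mapsto\pi(y)$ from the enhanced $L$-parameters of $M$ to the irreducible representations of the pure inner forms of $M$. Let $\Rr^{\mathrm{pure}}(M)$ be the sum of the Grothendieck groups of these forms. We identify it with $\bigoplus_\lambda\KK_\lambda$ by sending the standard module of $\pi(y)$ to $S(y)$. Consider two hypotheses.
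\begin{enumerate}
\item[(Ind)] For Levi subgroups $M\subset L$ and a parameter $(e,\tau)$ of $M$, the representation of $L$ induced from $S(e,\tau)$ is $\sum_{\tau'}[\tau'|_{A^M_e}:\tau]\,S(e,\tau')$. Here $\tau'$ runs over the irreducible representations of $A^L_e$.
\item[(KL)] For every $M$ and every parameter $y$ of $M$, we have $\pi(y)=B(y)$.
\end{enumerate}
For bounded parameters, (Ind) is the usual description of tempered induction. The general case follows from it when the correspondence respects the Langlands classification. Hypothesis (KL) is the $p$-adic Kazhdan--Lusztig hypothesis \cite[\S8]{Vo}; see \cite{So} for cases in which it is known. Here is the precise form of Theorem B.

\begin{thm}\label{thm:reductive}
Under \textup{(Ind)} and \textup{(KL)}, we have $D\pi(y)=\epsilon(y)\,\pi(\FF(y))$ for every $y$.
\end{thm}

\section{Important properties}\label{sec:prop}

We keep a general pair $(J,x)$.

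\subsection{An integral formula}

\begin{prop}\label{prop:int}
Let $(e,h,f)$ be a graded triple fixed by an element $s\in H$ of finite order. Then
\begin{equation}\label{eq:int}
\Phi\,\delta_{e,s}=(-1)^{\dim H^s}\int_{n\in X^s,\ \re\pair{n,f}\le0}\delta_{n,s}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:theta}, the value of the left side on $\mathcal F$ is $(-1)^{\dim H}\omega(s)\tr(s,(\Ft\mathcal F)_f)$. By (E3), this trace is the value of the integral on $\mathcal F$. The element $s$ acts orthogonally on $\fh$, so its eigenvalues other than $\pm1$ occur in inverse pairs. Hence $\omega(s)=(-1)^{\dim H-\dim H^s}$.
\end{proof}

\subsection{Levi subgroups}
Let $T\subset H$ be a torus. Restriction of sheaves to $X^T$ has as transpose the map $\iota:\KK(J^T,x)\to\KK(J,x)$ given by $\delta_{e,s}\mapsto\delta_{e,s}$.

\begin{prop}\label{prop:Levi}
We have $\Phi\circ\iota=\iota\circ\Phi$.
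\end{prop}

\begin{proof}
Take the triple and $s$ in \eqref{eq:int} to be fixed by $T$. The domain and the integrand are then $T$-invariant, so (E2) lets us replace $X^s$ by $X^{s,T}$. The nonzero weights of $T$ on $\fh^s$ occur in opposite pairs, so $\dim H^s\equiv\dim H^{s,T}\pmod2$.
\end{proof}

\subsection{Elliptic pairs}
Fix a central torus $Z\subset J$. Let $s\in H$ have finite order, and let $n$ belong to $X^s$ or $(X^*)^s$. We call $(n,s)$ \emph{elliptic} if every torus of $H^s$ fixing $n$ is contained in $Z$.

\begin{prop}\label{prop:ell}
For every pair $(e,s)$, the difference $\Phi\,\delta_{e,s}-(-1)^{\dim Z}\delta_{e,s}$ is a linear combination of forms $\delta_{n,s}$ with $n\in X^s$ and $(n,s)$ not elliptic.
\end{prop}

\begin{proof}
Choose a graded triple $(e,h,f)$ in $\fj^s$. If $(e,s)$ is not elliptic, some torus $T\not\subset Z$ of $H^s$ fixes the triple. By (E2), the integral \eqref{eq:int} can be taken over $X^{s,T}$, and no point of this space gives an elliptic pair.

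Suppose that $(e,s)$ is elliptic. Then so is $(f,s)$. The semisimple element $x-h/2$ centralizes the triple, so it lies in $\Lie Z$. Hence the grading of $\fj^s$ is the one defined by $h/2$. By $\mathfrak{sl}_2$-theory, the $H^s$-orbits $U$ of $e$ and $U^*$ of $f$ are open in $X^s$ and $(X^*)^s$. Moreover $Z_{H^s}(e)$ centralizes the triple, so it is reductive, with identity component $Z$. It follows that $U$ is affine, and that
\[
N:=\dim X^s=\dim H^s-\dim Z.
\]
The same argument shows that any elliptic point has an open orbit. So $U$ and $U^*$ are exactly the sets of elliptic points.

By \eqref{eq:int}, $\Phi\,\delta_{e,s}$ equals $(-1)^{\dim H^s}\gamma\,\delta_{e,s}$ modulo non-elliptic terms, where $\gamma=\Ft(1_U)(f)\in\Z$. We must prove that $\gamma=(-1)^N$.

A point $\xi\notin U^*$ of $(X^*)^s$ is fixed by a torus $T\not\subset Z$ of $H^s$. Since $U^T$ is empty, (E2) gives $\Ft(1_U)(\xi)=0$. Thus $\Ft(1_U)=\gamma\,1_{U^*}$. In the same way $\Ft(1_{U^*})=\gamma'\,1_U$ with $\gamma'\in\Z$. Fourier inversion gives $\gamma\gamma'=1$, so $\gamma=\pm1$.

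Finally, the inclusion $j:U\to X^s$ is affine, so $j_!\C[N]$ is perverse \cite[4.1.3]{BBD}. Therefore $\Ft(j_!\C)[2N]$ is perverse. On the open orbit $U^*$, the complex $\Ft(j_!\C)$ is then a local system placed in degree $N$. Hence $(-1)^N\gamma\ge0$.
\end{proof}

\section{Proof in the case of reductive groups}\label{sec:proofred}

We prove Theorem \ref{thm:reductive}. By (KL), \eqref{eq:PhiB} and $D^2=1$, it suffices to show that $D=\Phi$ on $\Rr^{\mathrm{pure}}(G)$. By induction on the semisimple rank, we may assume this for the proper Levi subgroups.

\subsection{}
Let $Z$ be the identity component of $Z(G^\vee)^{W_F}$. It has dimension $\dim A_G$, and we use it to define elliptic pairs. Let $I\subset\Rr^{\mathrm{pure}}(G)$ be the span of the representations induced from proper Levi subgroups.

For a Levi subgroup $M$, let $T$ be the identity component of $Z(M^\vee)^{W_F}$. If $\lambda$ factors through ${}^LM$, then the pair attached to $\lambda$ and $M$ is $(J^T,x)$. Hypothesis (Ind) says exactly that induction from $M$ is the map $\iota$.

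Conversely, suppose that $(n,s)$ is fixed by a torus $T\not\subset Z$ of $H$. The centralizer of $T$ in ${}^LG$ contains the image of $\lambda$, so it is a proper Levi subgroup of ${}^LG$ \cite[\S3]{Bor}. After conjugation it is some ${}^LM$. Hence $\delta_{n,s}\in I$.

\subsection{}
Both $D$ and $\Phi$ commute with induction, by \ref{sub:Aubert} and Proposition \ref{prop:Levi}. By the induction hypothesis they agree on $I$, and they preserve $I$. Modulo $I$, both act by $(-1)^{\dim A_G}$. For $D$ this is clear from its definition, and for $\Phi$ it is Proposition \ref{prop:ell}.

Therefore $Q=D\Phi-1$ vanishes on $I$ and takes values in $I$. Thus $Q^2=0$, and
\[
(D\Phi)^k\pi(y)=\pi(y)+k\,Q\pi(y)\qquad(k\ge1).
\]
By (KL) and \eqref{eq:PhiB}, $\Phi$ permutes the irreducible representations up to sign, and so does $D$. So the left side is plus or minus an irreducible representation for every $k$. This forces $Q\pi(y)=0$. Hence $D=\Phi$. \qed

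\section{The theory of derivatives}\label{sec:der}

In this section and the next, we fix a tower satisfying (C1)--(C3).

\subsection{Derivatives of representations}

\begin{lem}\label{lem:JacD}
We have $\Jac_\rho\circ D=-D\circ\Jac_{\rho^\vee}$.
\end{lem}

\begin{proof}
The antipode reverses the coproduct and sends $\rho$ to $-\rho$, so $\ell_\rho\mathsf A=-\mathsf Ar_\rho$ and $r_\rho\mathsf A=-\mathsf A\ell_\rho$. By \eqref{eq:Leib} and \eqref{eq:Dclass},
\[
\Jac_\rho Dv=\sum\Bigl(-\mathsf A(r_\rho v_{(1)})\rtimes v_{(2)}-\mathsf A(\ell_{\rho^\vee}v_{(1)})\rtimes v_{(2)}+\mathsf A(v_{(1)})\rtimes\Jac_\rho v_{(2)}\Bigr).
\]
Transitivity of Jacquet functors gives $(r_\rho\otimes1)\mu^*=(1\otimes\Jac_\rho)\mu^*$ and $(\ell_{\rho^\vee}\otimes1)\mu^*=\mu^*\Jac_{\rho^\vee}$. So the first and third terms cancel, and the second is $-D\Jac_{\rho^\vee}v$.
\end{proof}

The next lemma is a variant of an argument of Bernstein, Deligne and Kazhdan \cite[\S5]{BDK}.

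\begin{lem}\label{lem:kernel}
If $v\in\II\rtimes\Rr$ and $\Jac_\rho v=0$ for all $\rho$, then $v=0$.
\end{lem}

\begin{proof}
We first show that the common kernel of the $\ell_\rho$ in $\Rr^{\GL}$ is $\C$. Let $u$ be a nonconstant polynomial, and let $\Delta=[a,b]_\rho$ be a longest segment occurring in it. The iterated commutator of $\ell_{\rho|\cdot|^a},\dots,\ell_{\rho|\cdot|^b}$ is a derivation. It sends $\Delta$ to $1$ and kills every other segment of at most the same length. So it sends $u$ to $\partial u/\partial\Delta\ne0$.

Now $(\ell_\rho\otimes1)\mu^*v=\mu^*\Jac_\rho v=0$ for all $\rho$, so $\mu^*v=1\otimes v$. Define $\Psi(w)=\sum w_{(1)}\rtimes w_{(2)}$ for $w\in\Rr$. Then $\Psi v=v$. By \eqref{eq:Tadic}, $\Psi(u\rtimes w)=\psi(u)\rtimes\Psi(w)$, where $\psi(u)=\sum u_{(1)}u_{(2)}u_{(3)}^\vee$. The map $\psi$ is a ring homomorphism, and $\psi(\Delta)\equiv2\Delta+\Delta^\vee$ modulo $\II^2$. Also $\Psi$ is the identity modulo $\II\rtimes\Rr$, and $\Delta^\vee$ acts as $\Delta$ does. Hence $\Psi$ acts by $3^k$ on $(\II^k\rtimes\Rr)/(\II^{k+1}\rtimes\Rr)$.

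For $k\ge1$, a fixed vector of $\Psi$ lying in $\II^k\rtimes\Rr$ therefore lies in $\II^{k+1}\rtimes\Rr$. So $v$ lies in all these spaces, and it is zero for reasons of degree.
\end{proof}

\subsection{Derivatives of orbits}
We use the model of \ref{sub:model}. Let $L\subset V_\rho$ be an isotropic line. Then $L^\perp/L$ is a space of the same kind, attached to $\lambda-\rho-\rho^\vee$. An element $n$ of $X$ or $X^*$ with $nL=0$ induces an endomorphism $n_L$ of $L^\perp/L$. Define $\partial_\rho:\MM\to\MM$ by
\[
\partial_\rho[e]=\int_{L\subset V_\rho,\ eL=0}[e_L]\qquad(e\in X),
\]
where $L$ runs over isotropic lines.

\begin{lem}\label{lem:partial}
On discrete multisegments, $\partial_\rho$ is the map of \ref{sub:endo}. For $u\in\Rr^{\GL}$ and $v\in\MM$,
\[
\partial_\rho(u\cdot v)=(\ell_\rho u+r_{\rho^\vee}u)\cdot v+u\cdot\partial_\rho v.
\]
For $f\in X^*$, we have $\int_{L\subset V_\rho,\ fL=0}[f_L]=\partial_{\rho^\vee}[f]$.
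\end{lem}

\begin{proof}
Write the multisegment of $e$ as $\sum_{i=1}^k(\Delta_i+\Delta_i^\vee)+\fa$, with $\fa$ discrete. Correspondingly $V=\bigoplus_i(U_i\oplus U_i^*)\oplus V^0$, where $U_i$ is an isotropic Jordan string of type $\Delta_i$. The torus $(\C^\times)^k$ which scales each $U_i$, and $U_i^*$ inversely, lies in $H$ and fixes $e$. By (E2) we need only count the lines contained in one of $U_i$, $U_i^*$, $V^0$.

Each of these spaces contains at most one line of $V_\rho$ killed by $e$, namely the end of a string ending with $\rho$. If this line is in $U_i$, then passing to $L^\perp/L$ replaces $\Delta_i$ by $\Delta_i^-$, and $\Delta_i^\vee$ by the dual of $\Delta_i^-$. This is the term $\ell_\rho\Delta_i$. A line in $U_i^*$ gives the term $r_{\rho^\vee}\Delta_i$ in the same way. A line in $V^0$ is the end of a good segment $\Delta$ of $\fa$. It is isotropic exactly when $\Delta$ has length at least $2$, and then $\Delta$ is replaced by ${}^-\Delta^-$. This proves the first two assertions.

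The kernel of $f$ is spanned by the beginnings of the strings. The same count therefore gives the terms $r_\rho\Delta_i$ and $\ell_{\rho^\vee}\Delta_i$, and shortens the segment of $\fa$ that begins with $\rho$, which is the one that ends with $\rho^\vee$.
\end{proof}

Define $\Phi_0:\MM\to\MM$ by
\[
\Phi_0[f]=(-1)^{\dim H}\int_{n\in X,\ \re\pair{n,f}\le0}[n]\qquad(f\in X^*).
\]
The next statement is a version, for functions, of the compatibility of Lusztig's induction with the Fourier transform \cite{Lu}.

\begin{lem}\label{lem:Phi0}
We have $\partial_\rho\circ\Phi_0=-\Phi_0\circ\partial_{\rho^\vee}$.
\end{lem}

\begin{proof}
By Fubini's theorem,
\[
\partial_\rho\Phi_0[f]=(-1)^{\dim H}\int_{L\subset V_\rho}\ \int_{n\in X,\ nL=0,\ \re\pair{n,f}\le0}[n_L].
\]
Fix $L$, and let $H',X'$ be attached to $L^\perp/L$. The stabilizer of $L$ in $\fj$ is a graded parabolic subalgebra $\mathfrak p$, whose nilradical $\mathfrak u$ has orthogonal $\mathfrak p$. The condition $nL=0$ means $n\in\mathfrak p_1$. The map $n\mapsto n_L$ is a linear surjection $\mathfrak p_1\to X'$ with kernel $\mathfrak u_1$.

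If $fL\ne0$, then $f\notin\mathfrak p$, so $\pair{\cdot,f}$ is nonzero on $\mathfrak u_1$. Each fibre then meets the domain in a closed half-space, and the inner integral vanishes by (E1).

If $fL=0$, then $\pair{n,f}=\pair{n_L,f_L}$, and the inner integral is $(-1)^{\dim H'}\Phi_0[f_L]$. The rank of $H'$ is one less than that of $H$, so $\dim H-\dim H'$ is odd. The last assertion of Lemma \ref{lem:partial} concludes the proof.
\end{proof}

\subsection{Derivatives and the Fourier transform}

\begin{prop}\label{prop:JacPhi}
The operator $\Phi$ preserves $\Rr$ and is the identity modulo $\II\rtimes\Rr$. Moreover $\Jac_\rho\circ\Phi=-\Phi\circ\Jac_{\rho^\vee}$.
\end{prop}

\begin{proof}
Take $(e,s)$ as in \eqref{eq:Thetadelta}. Then $X^{\pm s}$ and $H^{\pm s}$ are the products of the spaces and groups attached to the two eigenspaces of $s$. Since $\Ft$ commutes with external products, \eqref{eq:int} gives
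\begin{equation}\label{eq:PhiTheta}
\Phi\,\Theta(v',v'')=\Theta(\Phi_0v',\Phi_0v'').
\end{equation}
In particular $\Phi$ preserves $\Rr$.

Take $Z=1$. A pair $(n,s)$ is elliptic exactly when both of its multisegments are discrete. Otherwise the corresponding element $\Theta$ lies in $\II\rtimes\Rr$, by \eqref{eq:bal}. Proposition \ref{prop:ell} now gives the second assertion.

Finally, we claim that
\[
\Jac_\rho\Theta(v',v'')=\Theta(\partial_\rho v',v'')+\Theta(v',\partial_\rho v'')
\]
for all $v',v''$. For discrete multisegments this is (C3). By \eqref{eq:Leib}, \eqref{eq:bal} and Lemma \ref{lem:partial}, the formula remains true when $v'$ or $v''$ is multiplied by an element of $\Rr^{\GL}$. Discrete multisegments generate $\MM$, so the claim follows. Together with \eqref{eq:PhiTheta} and Lemma \ref{lem:Phi0}, it gives the last assertion.
\end{proof}

\section{Proof in the case of classical groups}\label{sec:proofcl}

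\subsection{Equality of the operators}

\begin{prop}\label{prop:DPhi}
We have $D=\Phi$ on $\Rr$.
\end{prop}

\begin{proof}
We argue by induction on the degree of a homogeneous element $v$. Both operators are the identity modulo $\II\rtimes\Rr$, so $(D-\Phi)v\in\II\rtimes\Rr$. By Lemma \ref{lem:JacD}, Proposition \ref{prop:JacPhi} and the induction hypothesis,
\[
\Jac_\rho(D-\Phi)v=-(D-\Phi)\Jac_{\rho^\vee}v=0
\]
for all $\rho$. Now apply Lemma \ref{lem:kernel}.
\end{proof}

\subsection{Equality of the permutations}
We do not assume that $\pi(y)=B(y)$. Instead we use the following form of the uniqueness in the Bruhat decomposition.

\begin{lem}\label{lem:Bruhat}
Let $S(y)$ be a basis of a vector space, indexed by a totally ordered set. Let $P(y)$ be a second basis, with $P(y)\in S(y)+\operatorname{span}\{S(y'):y'<y\}$. Suppose that an operator $D$ satisfies $DP(y)=a_yP(w(y))$, for a permutation $w$ and nonzero scalars $a_y$. Then $w$ and the $a_y$ depend only on $D$ and on the basis $S$.
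\end{lem}

\begin{proof}
The leading index and the leading coefficient of a nonzero vector are the same in the two bases. Let $v$ have leading index $y$ and leading coefficient $1$. The coefficient of $P(w(y))$ in $Dv$ is $a_y$. So the leading index of $Dv$ is at least $w(y)$, and equality holds for $v=P(y)$. Thus $w(y)$ is the smallest possible leading index of $Dv$, and $a_y$ is the leading coefficient whenever this minimum is attained. This description does not involve $P$.
\end{proof}

Order $\YY$ totally, in a way that refines the comparison of the numbers $\|y\|$. By \eqref{eq:tripi}, the basis $\pi(y)$ is triangular in the sense of the lemma. We check the same for $B(y)$.

For a segment of length $l$, the squares of the distances of its exponents from its center add up to $(l^3-l)/12=\frac12\sum_{k=1}^{l-1}k(l-k)$. Write $a(\rho)$ for the exponent of $\rho$. For $y=(e,\tau)\in\YY_\lambda$, we obtain
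\[
\sum_\rho\deg(\rho)\,a(\rho)^2\dim V_\rho=\|y\|^2+\frac12\sum_\rho\sum_{k\ge1}k\deg(\rho)\operatorname{rank}(e^k|_{V_\rho}).
\]
The left side depends only on $\lambda$. The ranks on the right are lower semicontinuous in $e$, and they determine its multisegment. So $\|y'\|<\|y\|$ whenever $C(y)$ lies in the boundary of $C(y')$. By \eqref{eq:triB}, the basis $B(y)$ is triangular.

The operator $D=\Phi$ permutes both bases up to sign. Lemma \ref{lem:Bruhat} and \eqref{eq:PhiB} give $D\pi(\FF(y))=\epsilon(y)\pi(y)$. Since $D^2=1$, we conclude that
\begin{equation}\label{eq:final}
D\pi(y)=\epsilon(y)\,\pi(\FF(y))\qquad(y\in\YY).
\end{equation}

\subsection{Comparison with the algorithm}
It remains to prove that $\FF=\AD$. The space $X$, the group $H$ and the character $\omega$ are products over the lines, and $\PP(y)$ is an external product. So $\FF$ acts line by line. On one line, $X$ and $H$ depend only on the type of the line and on the dimensions of the $V_\rho$. Hence $\FF$, like $\AD$, is given by a rule that depends only on the type.

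All five types occur for the split tower $\SO_{2n+1}(\mathbb Q_p)$. The trivial character gives the good half-integral and bad integral lines. A two-dimensional irreducible symplectic representation of the Weil group gives the good integral and bad half-integral lines. A unitary character which is not self-dual gives an ugly line.

Let $y$ be supported on one of these lines. Choose an irreducible symplectic $\rho_0$ lying on another line. Let $y_0$ be $[0,0]_{\rho_0}$, with its sign chosen so that the product of all the signs of $y+y_0$ is $1$. Then $y+y_0$ is the Langlands datum of a representation of a split group $\SO_{2n+1}(\mathbb Q_p)$. By \eqref{eq:final} and Theorem \ref{thm:LM}, we have $\FF(y+y_0)=\AD(y+y_0)$. Therefore $\FF(y)=\AD(y)$. This completes the proof of Theorem \ref{thm:classical}. \qed

\begin{rem}\label{rem:O}
One Witt tower is missing from Theorem A, that of the non-quasi-split groups $\OO(W)$. For it, (C3) with $\deg\fa$ odd uses the character identities on the non-neutral component. These are included in the summary of known results in \cite[\S1]{CHL}, and with them Theorem \ref{thm:classical} applies. However, \cite{MR} states the identities on $\SO(W)$ only.

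If only the latter are used, we have (C3) for $\fa$ and $\fb$ of even degree. The elements $\Theta([\m'],[\m''])$ with both degrees even span the subspace of $\Rr$ fixed by the twist by $\det$. This subspace is stable under $D$, $\Phi$ and $\Jac_\rho$. The proof applies to it, with orbit sums under the twist as bases. It gives Theorem A up to that twist, that is, for $\SO(W)$ up to the outer automorphism.
\end{rem}

\section{Consequences}\label{sec:cons}

\subsection{ABV-packets}
Let $C\subset X$ be an orbit. The closure of its conormal bundle in $X\times X^*$ is also the closure of the conormal bundle of an orbit $C^*\subset X^*$. The Pyasetskii dual of $C$ is $\widehat C=\theta^{-1}(C^*)$. For classical groups, it is the orbit having the same multisegment as $C^*$.

Let $m_C(y)\ge0$ be the multiplicity of this conormal variety in the characteristic cycle of $\PP(y)$. Fix a pure inner form, and let $y$ run over its parameters in $\YY_\lambda$. The ABV-packet of $C$ and its distribution are \cite{Vo,CFMMX,CHL}
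\[
\Pi_C=\{\pi(y):m_C(y)\ne0\},\qquad\eta_C=\sum_y(-1)^{\dim C-d(y)}m_C(y)\,\pi(y).
\]

\begin{cor}\label{cor:ABV}
Under the assumptions of Theorem \ref{thm:classical} or of Theorem \ref{thm:reductive}, for every orbit $C$,
\[
\{\widehat\pi:\pi\in\Pi_C\}=\Pi_{\widehat C},\qquad D\eta_C=(-1)^{\dim H+\dim X+\dim C+\dim\widehat C}\,\eta_{\widehat C}.
\]
Moreover, the orbit of $\widehat{\pi(y)}$ contains $\widehat{C(y)}$ in its closure.
\end{cor}

\begin{proof}
The Fourier transform preserves characteristic cycles. Pullback by the antilinear isomorphism $\theta$ preserves their multiplicities, and the twist by $\omega$ does not change the underlying complex. Hence $m_{\widehat C}(\FF(y))=m_C(y)$. The two formulas now follow from $D\pi(y)=\epsilon(y)\pi(\FF(y))$. For $C=C(y)$ we have $m_C(y)\ne0$, so $\widehat C$ lies in the support of $\PP(\FF(y))$.
\end{proof}

\subsection{Positive characteristic}
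Let $F$ have characteristic $p>0$, and let $G$ be split $\SO_{2n+1}$ or $\Sp_{2n}$. Fix $m\ge1$, and let $K_m$ be the principal congruence subgroup of level $m$. By Kazhdan's theorem \cite{Ka}, for every sufficiently close field $F'$ of characteristic $0$ there is an isomorphism of Hecke algebras $\mathcal H(G(F),K_m)\simeq\mathcal H(G(F'),K_m')$. It gives a bijection $\pi\mapsto\pi'$ between the irreducible representations with nonzero fixed vectors. One defines the Langlands data of $\pi$ by transporting those of $\pi'$. This is the method by which Ganapathy and Varma \cite{GV} construct the correspondence over $F$, under restrictions on $p$.

\begin{cor}\label{cor:charp}
For any such $F'$, if $\pi$ has Langlands data $y$, then $\widehat\pi$ has nonzero $K_m$-fixed vectors and has Langlands data $\FF(y)=\AD(y)$.
\end{cor}

\begin{proof}
The representations generated by their $K_m$-fixed vectors form a direct factor of the category of smooth representations. This factor is equivalent to the category of $\mathcal H(G(F),K_m)$-modules \cite[3.9]{Be}. So $\pi\mapsto\pi'$ preserves the groups $\operatorname{Ext}^i$.

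Let $d$ be the largest integer such that $\operatorname{Ext}^d(\pi,\pi_1)\ne0$ for some irreducible $\pi_1$. By the duality theorem of Schneider and Stuhler, in the form of \cite[Theorem 1]{NP}, this $\pi_1$ is unique and equal to $\widehat\pi$. Hence $\widehat\pi$ lies in the same factor, and $(\widehat\pi)'=\widehat{\pi'}$. Now apply Theorem \ref{thm:classical} over $F'$.
\end{proof}

\end{document}
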